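\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\N}{\mathbb N}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\C}{\mathbb C}
\newcommand*{\U}{\mathcal U}
\newcommand*{\Nor}{\mathcal N}
\newcommand*{\Bor}{\mathfrak B}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\basic}{\langle M,e_B\rangle}
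\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\begin{document}
\title[Uniqueness of Cartan subalgebras]{Uniqueness of Cartan subalgebras for actions of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cartan subalgebra; prime factor; acylindrically hyperbolic group; relative Stone--\v{C}ech compactification}
\subjclass[2020]{46L36; 20F65; 37A20}

\begin{abstract}
  We prove that the crossed product for any free, ergodic, probability measure preserving action of a countable acylindrically hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy, and that it is prime. The von Neumann algebra of such a group has no Cartan subalgebra, and it is prime if it is a factor. Neither weak amenability nor exactness is assumed. The proof studies measures on the Stone--\v{C}ech compactification of the group and on its compactification relative to a word length.
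\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A free, ergodic, probability measure preserving action of a countably infinite group~\(\Gamma\) on a space~\(X\) defines a II\(_1\) factor \(L^\infty(X)\rtimes\Gamma\). It contains \(L^\infty(X)\) as a Cartan subalgebra, and this inclusion is equivalent to the orbit equivalence relation of the action~\cite{FM}. So the factor alone remembers the orbits if its Cartan subalgebra is unique up to unitary conjugacy. The group~\(\Gamma\) is called \emph{Cartan-rigid} if this happens for all such actions.

Popa and Vaes \cite{PV1,PV2} proved that nonabelian free groups and nonelementary hyperbolic groups are Cartan-rigid, building on \cite{OP,CS}. Their proofs need the group to be weakly amenable. The later results for amalgamated free products~\cite{Ioana} and for central quotients of braid groups~\cite{CIK} rely on theirs. Without weak amenability, Boutonnet, Ioana and Peterson~\cite{BIP} obtain uniqueness among the \emph{weakly compact} Cartan subalgebras, for all properly proximal groups. To our knowledge, it has remained open whether all acylindrically hyperbolic groups are Cartan-rigid. This class contains the nonelementary relatively hyperbolic groups, most mapping class groups, and \(\mathrm{Out}(F_n)\) for \(n\ge2\) (see~\cite{Osin}). Its members need not be weakly amenable, nor even exact.

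This article shows that all countable acylindrically hyperbolic groups are Cartan-rigid, and so are their finite products. More generally, let an acylindrically hyperbolic group~\(\Gamma\) act on a tracial von Neumann algebra~\(B\) and let~\(N\) be a regular subalgebra of \(B\rtimes\Gamma\). We prove that~\(N\) embeds into~\(B\) in the sense of Popa if it is amenable relative to~\(B\), and that in any case \(N\) or its relative commutant embeds into~\(B\). Hence the group von Neumann algebra~\(L\Gamma\) has no Cartan subalgebra, and it is prime if it is a factor. For free groups, these are theorems of Voiculescu~\cite{Voiculescu} and Ge~\cite{Ge}. Primeness was known in many further special cases, see \cite{Ozawa,CSU,CKP}. Unlike \cite{PV1,PV2}, we say nothing about subalgebras that are not regular.

Our argument has a loose parallel in the method of Ko and Meyer~\cite{KM}. They extend actions to a relative Stone--\v{C}ech compactification and then use a uniqueness property to show that the enlarged object is the original one. We need only their definition of this compactification. The group~\(\Gamma\) is a space over~\(\N\) through the word length for a suitable generating set, which is usually infinite. This gives three nested spaces \(\Gamma\subseteq\beta_\N\Gamma\subseteq\beta\Gamma\) with left and right actions of~\(\Gamma\). A random walk on the unitary group of~\(N\) has limit measures on~\(\beta\Gamma\). If our theorem fails for~\(N\), then these measures vanish on~\(\beta_\N\Gamma\), and their values on ``half-spaces'' do not depend on the random walk. This uniqueness forces the operators that represent these values to lie in the crossed product. Their traces then give an invariant mean on the half-spaces, which cannot exist. The use of both actions on~\(\beta\Gamma\) for von Neumann algebras, and of right invariant Borel sets, goes back to \cite{Ozawa,BIP}.

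The uniqueness rests on an estimate for the Fourier support of a product of two operators. It is in the spirit of Popa's asymptotic orthogonality~\cite{Popa:injective}. Its proof adapts the idea of Cotlar's identity, which Mei and Ricard~\cite{MR} used for Hilbert transforms on free groups.

Section~\ref{sec:prep} collects the results that we quote. Section~\ref{sec:gate} contains all the geometry. In Section~\ref{sec:SC}, we pass to the compactifications. The estimate for products is proved in Section~\ref{sec:product} and applied to the limit measures in Section~\ref{sec:limit}. In Section~\ref{sec:main}, we deduce the main theorem. We end with two examples. The first concerns mapping class groups, and the second shows that acylindricity is needed.

\section{Preparations}
\label{sec:prep}

We first recall some facts about groups and then some about crossed products.

\begin{definition}[\cite{Osin}]
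  An isometric group action is \emph{acylindrical} if for every \(R>0\) there are \(D,n_0\) such that, for any two points at distance at least~\(D\), at most~\(n_0\) group elements move both points by at most~\(R\). A group is \emph{acylindrically hyperbolic} if it has an acylindrical action on a hyperbolic geodesic space that is nonelementary, that is, has more than two limit points.
\end{definition}

\begin{theorem}[\cite{Balasubramanya}]
  \label{the:quasitree}
  An acylindrically hyperbolic group has a generating set such that the Cayley graph is quasi-isometric to a tree and the action of the group on it is acylindrical and nonelementary.
\end{theorem}

Unless stated otherwise, \(\Gamma\) is a countable acylindrically hyperbolic group with such a generating set. Let \(\abs{g}\) be the word length, \(d(g,h)\defeq\abs{g^{-1}h}\), and \(\Gamma_r\defeq\{g:\abs{g}\le r\}\). The balls \(p\Gamma_r\) may be infinite. Paths, geodesics and connected subsets of~\(\Gamma\) refer to the Cayley graph. We write \(S^c\defeq\Gamma\setminus S\).

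\begin{lemma}
  \label{lem:bottleneck}
  There are \(s,t\in\Gamma\) and an integer \(\delta\ge1\) such that
  \begin{enumerate}
  \item \(\abs{s^j}\to\infty\) and \(\abs{t^j}\to\infty\) for \(\abs{j}\to\infty\);
  \item \(\Gamma_\delta\) meets every path from \(s^i\) to~\(t^j\), for all \(i,j\in\Z\);
  \item if \(p\) is on a geodesic from \(g\) to~\(h\), then \(p\Gamma_\delta\) meets every path from \(g\) to~\(h\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  Statement~(3) for large~\(\delta\) is the bottleneck property of~\cite{Manning}. Indeed, let~\(\phi\) be a quasi-isometry to a tree. By the Morse Lemma, \(\phi(p)\) is uniformly close to a point on the segment \([\phi(g),\phi(h)]\). The image of any path from \(g\) to~\(h\) has bounded steps, so it comes uniformly close to each point on this segment.

  By \cite[Theorem~1.1]{Osin}, there are loxodromic elements \(s,t\) without a common limit point. They satisfy~(1), and the Gromov products of \(s^i\) and~\(t^j\) at~\(e\) are bounded. So geodesics from \(s^i\) to~\(t^j\) come uniformly close to~\(e\). Now~(3) gives~(2) after increasing~\(\delta\).
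\end{proof}

Let \(B\) be a von Neumann algebra with separable predual and a faithful, normal, tracial state, and let~\(\Gamma\) act on~\(B\) by trace preserving automorphisms. Let \(M\defeq B\rtimes\Gamma\), with its trace~\(\tau\) and unitaries~\(u_g\) for \(g\in\Gamma\). Let~\(M_0\) be the linear span of the subspaces~\(Bu_g\). By Kaplansky's Theorem, the unit ball of~\(M_0\) is \(\norm{\cdot}_2\)-dense in that of~\(M\). The algebra~\(M\) acts on \(L^2M\) by left multiplication, and we put \(\rho(a)\xi\defeq\xi a\). Then \(\rho(M)'=M\). Subalgebras of~\(M\) are unital von Neumann subalgebras, and~\(E_Q\) is the trace preserving expectation onto~\(Q\).

The basic construction \(\basic=\rho(B)'\) has a semifinite trace with \(\Tr(ye_By')=\tau(yy')\) for \(y,y'\in M\). For \(S\subseteq\Gamma\), it contains the projection \(P_S\defeq\sum_{g\in S}u_ge_Bu_g^*\) onto the closed span of \(Bu_g\) for \(g\in S\). This embeds \(\ell^\infty(\Gamma)\) into~\(\basic\). The projection~\(P_S\) commutes with \(B\) and~\(\rho(B)\), and
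\begin{equation}
  \label{eq:covariance}
  u_gP_Su_g^*=P_{gS},\qquad \rho(u_g)P_S\rho(u_g)^*=P_{Sg}.
\end{equation}
For \(x\in M\), we write \(x_S\in L^2M\) for the image of the vector~\(x\) under~\(P_S\), and \(x_g\defeq x_{\{g\}}\in Bu_g\).

\begin{definition}
  A subalgebra \(N\subseteq M\) is \emph{regular} if its normaliser \(\Nor(N)\defeq\{v\in\U(M):vNv^*=N\}\) generates~\(M\). It is \emph{Cartan} if it is regular and maximal abelian. It is \emph{amenable relative to~\(B\)} if there is a state~\(\varphi\) on~\(\basic\) with \(\varphi|_M=\tau\) and \(\varphi(a^*Za)=\varphi(Z)\) for all \(a\in\U(N)\), \(Z\in\basic\) (see~\cite{OP}).
\end{definition}

Amenable subalgebras are amenable relative to~\(B\). For abelian~\(N\), we get~\(\varphi\) by averaging the vector states of \(a\in\U(N)\) with an invariant mean.

\begin{theorem}[{\cite[Theorem~2.1, Corollary~2.3]{Popa:strong}, \cite[Theorem~A.1]{Popa:Betti}}]
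  \label{the:Popa}
  For subalgebras \(N,Q\subseteq M\), exactly one of the following holds:
  \begin{enumerate}
  \item there are \(w_n\in\U(N)\) with \(\norm{E_Q(yw_ny')}_2\to0\) for all \(y,y'\in M\);
  \item there are projections \(p\in N\), \(q\in Q\), a normal unital \(^*\)-homomorphism \(\theta\colon pNp\to qQq\), and a nonzero partial isometry \(w\in pMq\) with \(aw=w\theta(a)\) for all \(a\in pNp\).
  \end{enumerate}
  We write \(N\prec Q\) in the second case. Two Cartan subalgebras \(N,Q\) of a II\(_1\) factor with \(N\prec Q\) are unitarily conjugate.
\end{theorem}

\section{A gate in the Cayley graph}
\label{sec:gate}

We are going to construct two half-spaces \(V\) and~\(W\) that lie at the opposite ends of a long geodesic segment. We think of the segment as a gate, through which every path from \(V\) to~\(W\) must pass.

\begin{definition}
  A subset \(T\subseteq\Gamma\) is a \emph{cut} if there is \(r\in\N\) such that~\(\Gamma_r\) meets every path from \(T\) to~\(T^c\).
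\end{definition}

Complements and left translates of cuts are again cuts.

\begin{proposition}
  \label{pro:gate}
  There are cuts \(V\) and \(W\subseteq W'\) with \(V\cap W'=\emptyset\), and a finite set \(K=K^{-1}\subseteq\Gamma\) containing~\(e\), with the following properties.
  \begin{enumerate}[label=\textup{(G\arabic*)}]
  \item \label{G1} Each of the sets \(V^c\) and~\(W^c\) has infinitely many pairwise disjoint left translates.
  \item \label{G2} Let \(\Sigma\defeq\{k\in\Gamma: kW\subseteq W,\ V\subseteq kV\}\). If \(V\cap kV\neq\emptyset\) and \(W\cap kW\neq\emptyset\), then \(k\in K\cup\Sigma\cup\Sigma^{-1}\).
  \item \label{G3} The set \(Wh\setminus W'\) is finite for each \(h\in\Gamma\).
  \item \label{G4} For each \(r\in\N\), there is~\(C_r\) such that no element of~\(\Gamma\) belongs to~\(gW'\) for more than~\(C_r\) elements \(g\in\Gamma_r\cap V^{-1}\).
  \item \label{G5} For each cut~\(T\) and each \(h\in\Gamma\), there is \(r\in\N\) such that \(ghW'\subseteq T\) for all \(g\in T\setminus\Gamma_r\) with \(gh\in V^{-1}\).
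  \end{enumerate}
\end{proposition}

\begin{proof}
  For a ball~\(O\) and \(p\notin O\), let \(C(O,p)\) be the connected component of~\(p\) in~\(O^c\). We use two facts throughout. A connected set that avoids~\(O\) is either contained in \(C(O,p)\) or disjoint from it. And the sets \(C(O,p)\cup O\) and \(C(O,p)^c\) are connected, because~\(O\) is connected and each component of~\(O^c\) is adjacent to it.

  Let \(s,t,\delta\) be as in Lemma~\ref{lem:bottleneck}. Let \(D>2\delta\) and~\(n_0\) be integer acylindricity constants for \(R=14\delta\). Put \(p_0\defeq e\) and \(p_2\defeq t^n\), where \(\abs{t^n}\ge2D\). Choose~\(p_1\) on a geodesic from \(p_0\) to~\(p_2\), at distance at least~\(D\) from both. The balls \(O_i\defeq p_i\Gamma_\delta\) are pairwise disjoint. Define
  \[
    V\defeq C(O_0,p_2)^c,\qquad W'\defeq C(O_1,p_0)^c,\qquad W\defeq C(O_2,p_0)^c.
  \]
  These are cuts. Let~\(K\) be the finite set of elements that move both \(p_0\) and~\(p_2\) by at most~\(14\delta\).

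  The union of~\(O_1\) and the geodesic from \(p_1\) to~\(p_2\) avoids~\(O_0\), so \(O_1\subseteq V^c\). Thus the connected set~\(V\) avoids~\(O_1\). It contains~\(p_0\), so \(V\cap W'=\emptyset\). By Lemma~\ref{lem:bottleneck}.(3), \(p_2\notin C(O_1,p_0)\). Hence \(C(O_1,p_0)\) avoids~\(O_2\), and this gives \(W\subseteq W'\). It follows that every path from \(V\) to~\(W'\) meets \(O_0\) and~\(O_1\), and every path from \((W')^c\) to~\(W\) meets \(O_1\) and~\(O_2\). Since \(O_0\subseteq V\), every path from \(V\) to~\(W\) meets~\(O_0\) and later~\(O_2\).

  We prove~\ref{G1}. The sets \(V^c\) and \(t^{-n}W^c\) are of the form \(C=C(\Gamma_\delta,t^{\pm n})\). By Lemma~\ref{lem:bottleneck}.(2), \(C\) contains no power of~\(s\). Let \(\abs{s^j}>2\delta\). Then the ball \(s^j\Gamma_\delta\) avoids~\(\Gamma_\delta\), so it is disjoint from~\(C\). The connected set \(C\cup\Gamma_\delta\) therefore avoids \(s^j\Gamma_\delta\), and it contains \(e\notin s^jC\). Hence \(C\cap s^jC=\emptyset\). So the translates \(s^{jm}C\) for \(j\in\N\) are pairwise disjoint if~\(m\) is large.

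  We prove~\ref{G2}. Let \(k\notin K\) and let \(c_0,\dotsc,c_l\) be a geodesic with \(c_0\in V\cap kV\) and \(c_l\in W\cap kW\). There are \(i\le j\) and \(i'\le j'\) with
  \[
    c_i\in O_0,\qquad c_j\in O_2,\qquad c_{i'}\in kO_0,\qquad c_{j'}\in kO_2.
  \]
  Both \(j-i\) and \(j'-i'\) differ from \(d(p_0,p_2)\) by at most~\(2\delta\). So \(j'-j\) and \(i'-i\) differ by at most~\(4\delta\). Then \(\abs{j'-j}\le8\delta\) would imply \(k\in K\). Assume first that \(j'-j>8\delta\), so that \(i'-i>4\delta\). The connected set \(kO_2\cup\{c_{j'},\dotsc,c_l\}\) avoids~\(O_2\) and meets~\(W\), so it lies in~\(W\). Thus the connected set~\(W^c\) avoids~\(kO_2\). It shares the point~\(c_0\) with~\(kW^c\). Hence \(W^c\subseteq kW^c\). In the same way, \(O_0\cup\{c_0,\dotsc,c_i\}\) avoids~\(kO_0\) and lies in~\(kV\). So \(kV^c\) avoids~\(O_0\). It shares the point~\(c_l\) with~\(V^c\), and \(kV^c\subseteq V^c\) follows. This shows \(k\in\Sigma\). If \(j-j'>8\delta\), we exchange the roles of the gate and its translate and get \(k^{-1}\in\Sigma\).

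  For \(i\neq j\) and \(c,c'\in\Gamma\), at most~\(n_0\) elements~\(g\) satisfy \(c\in gO_i\) and \(c'\in gO_j\). Indeed, if \(g,g'\) both do, then \(g^{-1}g'\) moves \(p_i\) and~\(p_j\) by at most~\(2\delta\). Now if \(g\in W\) and \(gh\notin W'\), then a fixed geodesic from \(e\) to~\(h\) meets \(g^{-1}O_1\) and~\(g^{-1}O_2\). This leaves finitely many~\(g\) and proves~\ref{G3}. If \(g\in\Gamma_r\cap V^{-1}\) and \(h\in gW'\), then \(e\in gV\). So a fixed geodesic from \(e\) to~\(h\) meets \(gO_0\) and~\(gO_1\), and it does so within distance \(r+\abs{p_1}+\delta\) of~\(e\). This proves~\ref{G4} with \(C_r=n_0(r+\abs{p_1}+\delta+1)^2\).

  Finally, we prove~\ref{G5}. Let~\(\Gamma_{r_0}\) meet every path from \(T\) to~\(T^c\) and put \(r\defeq r_0+\abs{h}+\delta\). Let \(g\in T\setminus\Gamma_r\) and \(gh\in V^{-1}\). The ball~\(\Gamma_{r_0}\) avoids~\(ghO_0\) and contains \(e\in ghV\). So it is disjoint from~\(ghV^c\). The union of \(gh(V^c\cup O_0)\) and a geodesic from \(g\) to~\(gh\) is therefore a connected set that avoids~\(\Gamma_{r_0}\). It contains~\(g\), so it lies in~\(T\). And it contains~\(ghW'\).
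\end{proof}

We fix \(V\), \(W\), \(W'\) and~\(K\) from now on.

\section{The relative Stone--\v{C}ech compactification of the group}
\label{sec:SC}

\begin{definition}[{\cite[Section~4]{KM}}]
  Let \(\ell\colon Y\to Y_0\) be a continuous map to a locally compact Hausdorff space. The \emph{relative Stone--\v{C}ech compactification} \(\beta_{Y_0}Y\) is the spectrum of \(\mathrm{C_b}(Y)\cdot\ell^*(\mathrm C_0(Y_0))\).
\end{definition}

We take \(Y=\Gamma\). If~\(Y_0\) is a point, we get the spectrum~\(\beta\Gamma\) of \(\ell^\infty(\Gamma)\). The closure \(\overline S\subseteq\beta\Gamma\) of \(S\subseteq\Gamma\) is compact and open, and disjoint sets have disjoint closures. By the universal property, left and right translations extend to two commuting actions of~\(\Gamma\) on~\(\beta\Gamma\). The word length \(\Gamma\to\N\) gives a second space~\(\beta_\N\Gamma\). It is larger than~\(\Gamma\) when the generating set is infinite.

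\begin{lemma}
  \label{lem:cuts}
  The space~\(\beta_\N\Gamma\) is the open subset \(\bigcup_r\overline{\Gamma_r}\) of~\(\beta\Gamma\), and it is invariant under both actions. If~\(T\) is a cut, then \(\overline T\setminus\beta_\N\Gamma\) is right invariant.
\end{lemma}

\begin{proof}
  The algebra that defines~\(\beta_\N\Gamma\) is the closed ideal in \(\ell^\infty(\Gamma)\) generated by the characteristic functions of the balls~\(\Gamma_r\). This identifies its spectrum. It is invariant because a translation changes the length by a bounded amount. If exactly one of \(g\) and~\(gh\) lies in the cut~\(T\), then a geodesic between them meets a fixed ball. So the symmetric difference of \(T\) and~\(Th\) is bounded, and \(\overline T\) and~\(\overline Th\) agree outside~\(\beta_\N\Gamma\).
\end{proof}

Inside~\(\beta_\N\Gamma\), the closure of a cut need not be right invariant. We repair this for~\(W\) by enlarging it slightly. Let~\(\Bor\) be the \(\sigma\)-algebra of all Borel sets \(U\subseteq\beta\Gamma\) such that \(U\setminus\Gamma\) is right invariant. It is closed under left translations.

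\begin{lemma}
  \label{lem:thicken}
  There is \(\widetilde W\in\Bor\) with \(\overline W\subseteq\widetilde W\subseteq\overline{W'}\).
\end{lemma}

\begin{proof}
  Take \(\widetilde W\defeq W\cup\bigcup_{h\in\Gamma}(\overline{Wh}\setminus\Gamma)\) and use~\ref{G3}.
\end{proof}

A Borel set \(U\subseteq\beta\Gamma\) defines a projection
\[
  1_U\in\mathrm C(\beta\Gamma)^{**}\subseteq\basic^{**}\subseteq\Bound(L^2M)^{**},
\]
and \(1_{\overline S}=P_S\) for \(S\subseteq\Gamma\). We always extend states normally to biduals. For a state~\(\varphi\), the map \(U\mapsto\varphi(y'1_Uy)\) is the Radon measure that represents the functional \(f\mapsto\varphi(y'fy)\) on \(\mathrm C(\beta\Gamma)\).

\begin{lemma}
  \label{lem:right}
  Let~\(\psi\) be a state on \(\Bound(L^2M)\) with \(\psi(\rho(a))=\tau(a)\) for all \(a\in M\). Let \(U\subseteq\beta\Gamma\) be a right invariant Borel set and let \(Z=y'1_Uy\) with \(y,y'\in M\). Then \(\psi(\rho(v)^*Z\rho(v))=\psi(Z)\) for all \(v\in\U(M)\).
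\end{lemma}

\begin{proof}
  By~\eqref{eq:covariance}, \(Z\) commutes with \(\rho(M_0)\). Choose contractions \(a_i\in M_0\) with \(\norm{a_i-v}_2\to0\). The cyclic vector~\(\eta\) of~\(\psi\) satisfies \(\norm{\rho(a)\eta}=\norm{a}_2\) for \(a\in M\). So \(\rho(a_i)\eta\to\rho(v)\eta\) and \(\rho(a_i)^*\rho(a_i)\eta\to\eta\). Now take the limit in
  \(\langle Z\rho(a_i)\eta,\rho(a_i)\eta\rangle=\langle Z\eta,\rho(a_i)^*\rho(a_i)\eta\rangle\).
\end{proof}

\section{Multiplying through the gate}
\label{sec:product}

If~\(x\) is supported in~\(S\) and a vector~\(\eta\) is supported in~\(W\), then~\(x\eta\) is supported in~\(SW\). We need a version of this with small errors in the Hilbert space norms. This is not automatic because the truncation~\(x_S\) may have a huge operator norm. Property~\ref{G2} allows us to replace one truncated factor in each critical term by the original one.

\begin{proposition}
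  \label{pro:product}
  Let~\(\varphi\) be a state on~\(\basic\) with \(\varphi|_M=\tau\). Let \(S\subseteq V^{-1}\) and \(x\in M\) with \(\norm{x}\le1\). Then
  \[
    \norm{x_S}_2^2\le\varphi(x^*P_{SW}x)+(2\abs{K}+4)\,\varphi(P_{W^c})^{1/2}.
  \]
\end{proposition}

\begin{proof}
  We work in the GNS representation of~\(\varphi\). Its cyclic vector~\(\eta\) satisfies \(\norm{a\eta}=\norm{a}_2\) for \(a\in M\). So both sides are \(\norm{\cdot}_2\)-continuous in~\(x\), and we may assume \(x\in M_0\). Then all sums below are finite. We may also replace~\(S\) by the larger set \(\{g\in V^{-1}:gW\subseteq SW\}\), since this does not change~\(SW\). Then
  \begin{equation}
    \label{eq:forward}
    S\Sigma\subseteq S.
  \end{equation}
  Indeed, \(g\in S\) and \(k\in\Sigma\) give \(g^{-1}\in V\subseteq kV\) and \(gkW\subseteq gW\).

  Put \(y\defeq x_S\in M_0\), \(\eta'\defeq P_W\eta\), \(\eta''\defeq\eta-\eta'\), and \(\eps\defeq\norm{\eta''}=\varphi(P_{W^c})^{1/2}\). The vector~\(y\eta'\) lies in the range of~\(P_{SW}\). Therefore,
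  \begin{equation}
    \label{eq:test}
    \varphi(x^*P_{SW}x)=\norm{P_{SW}x\eta}^2\ge2\operatorname{Re}\langle x\eta,y\eta'\rangle-\norm{y\eta'}^2.
  \end{equation}
  We have \(\langle x\eta,y\eta'\rangle=\tau(y^*x)-\langle y^*x\eta,\eta''\rangle\). Since \(\tau(y^*x)=\norm{y}_2^2\) and \(\norm{y^*x}_2\le\norm{y}_2\norm{x}\le1\), this gives
  \begin{equation}
    \label{eq:cross}
    \operatorname{Re}\langle x\eta,y\eta'\rangle\ge\norm{y}_2^2-\eps.
  \end{equation}

  Next we expand
  \[
    \norm{y\eta'}^2=\sum_{k\in\Gamma}\langle c_k\eta',\eta'\rangle,\qquad
    c_k\defeq(y^*y)_k=\sum_{g\in S\cap Sk^{-1}}x_g^*x_{gk}\in Bu_k.
  \]
  If \(c_k\neq0\), then there is~\(g\) with \(g,gk\in V^{-1}\), so that \(g^{-1}\in V\cap kV\). The vector~\(c_k\eta'\) lies in the range of~\(P_{kW}\), so it is orthogonal to~\(\eta'\) unless \(W\cap kW\neq\emptyset\). By~\ref{G2}, only \(k\in K\cup\Sigma\cup\Sigma^{-1}\) contribute. We split this set as a disjoint union \(K\sqcup\Sigma_1\sqcup\Sigma_2^{-1}\) with \(\Sigma_1,\Sigma_2\subseteq\Sigma\setminus K\).

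  The Cauchy--Schwarz inequality for operators gives
  \[
    \norm{c_k}\le\norm[\Big]{\sum_gx_g^*x_g}=\norm{E_B(x^*x)}\le1.
  \]
  So \(\langle c_k\eta',\eta'\rangle\) differs from~\(\tau(c_k)\) by at most~\(2\eps\). Here \(\tau(c_e)=\norm{y}_2^2\) and \(\tau(c_k)=0\) for \(k\neq e\). Thus the sum over~\(K\) differs from~\(\norm{y}_2^2\) by at most~\(2\abs{K}\eps\).

  Now let \(k\in\Sigma\setminus K\). Then~\eqref{eq:forward} implies \(c_k=\sum_{g\in S}x_g^*x_{gk}=(y^*x)_k\). And \(kW\subseteq W\) implies
  \[
    \langle c_k\eta',\eta'\rangle=\langle c_k\eta',\eta\rangle=\tau(c_k)-\langle\eta'',c_k^*\eta\rangle=-\langle\eta'',c_k^*\eta\rangle.
  \]
  So the sum over~\(\Sigma_i\) is \(-\langle\eta'',c^*\eta\rangle\) with \(c=(y^*x)_{\Sigma_i}\). Its absolute value is at most \(\eps\norm{c}_2\le\eps\norm{y^*x}_2\le\eps\). Since \(c_{k^{-1}}=c_k^*\), the sum over~\(\Sigma_2^{-1}\) is the complex conjugate of the sum over~\(\Sigma_2\). Altogether, \(\norm{y\eta'}^2\le\norm{y}_2^2+(2\abs{K}+2)\eps\). We insert this and~\eqref{eq:cross} into~\eqref{eq:test} to finish the proof.
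\end{proof}

\section{Limit measures of a regular subalgebra}
\label{sec:limit}

In this section, we work under the following assumption, which will turn out to be contradictory.

\begin{assumption}
  \label{ass}
  The subalgebra \(N\subseteq M\) is regular and \(N\not\prec B\). In addition, \(N\) is amenable relative to~\(B\) or \(N'\cap M\not\prec B\).
\end{assumption}

We fix a free ultrafilter~\(\omega\) on~\(\N\). The second sentence of the assumption is used only in the next lemma.

\begin{lemma}
  \label{lem:state}
  There is a state~\(\varphi\) on~\(\basic\) with \(\varphi|_M=\tau\) and
  \begin{equation}
    \label{eq:central}
    \varphi(a^*y'1_Uya)=\varphi(y'1_Uy)\qquad\text{for all }U\in\Bor,\ y,y'\in M,\ a\in\U(N).
  \end{equation}
\end{lemma}

\begin{proof}
  If~\(N\) is amenable relative to~\(B\), take the state in the definition. Then the two sides of~\eqref{eq:central} are the same Radon measure.

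  Otherwise, choose \(w_n\in\U(N'\cap M)\) as in Theorem~\ref{the:Popa}.(1) for \(Q=B\). Put \(\varphi(Z)\defeq\lim_\omega\langle Zw_n,w_n\rangle\) for \(Z\in\Bound(L^2M)\). Then \(\varphi(y)=\varphi(\rho(y))=\tau(y)\) for \(y\in M\). If \(a\in\U(N)\), then \(aw_n=\rho(a)w_n\), so that \(\varphi(a^*Za)=\varphi(\rho(a)^*Z\rho(a))\). This identity passes to the bidual. Now Lemma~\ref{lem:right} gives~\eqref{eq:central} for the right invariant set \(U\setminus\Gamma\). For \(U\cap\Gamma\), both sides vanish because
  \[
    \varphi(y^*1_\Gamma y)=\sum_{g\in\Gamma}\lim_{n\to\omega}\norm{E_B(u_g^*yw_n)}_2^2=0\qquad\text{for all }y\in M.\qedhere
  \]
\end{proof}

We fix such a state~\(\varphi\).

\begin{definition}
  A \emph{random walk} in~\(N\) is a symmetric probability measure~\(\kappa\) on a countable subgroup of~\(\U(N)\) that generates~\(N\), with full support and \(\kappa(1)\ge1/2\). Let~\(\kappa^n\) be its \(n\)th convolution power. For \(z\in M\) and \(S\subseteq\Gamma\), let
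  \[
    \mu_{\kappa,z,n}(S)\defeq\sum_x\kappa^n(x)\,\norm{(zx)_S}_2^2.
  \]
  The \emph{limit measure}~\(\mu_{\kappa,z}\) is the Radon measure on~\(\beta\Gamma\) with \(\mu_{\kappa,z}(\overline S)=\lim_\omega\mu_{\kappa,z,n}(S)\) for all \(S\subseteq\Gamma\).
\end{definition}

All these measures have total mass~\(\norm{z}_2^2\). In any unitary representation of its support, \(\kappa\) acts by a positive contraction whose fixed vectors are the invariant vectors. So~\(\kappa^n\) converges strongly to the projection onto the invariant vectors. For the conjugation action on a normal \(N\)-bimodule, these are the vectors that commute with~\(N\). Hence the limit does not depend on~\(\kappa\).

\begin{lemma}
  \label{lem:no_atoms}
  \(\mu_{\kappa,z}(\Gamma)=0\) for all \(\kappa\) and~\(z\).
\end{lemma}

\begin{proof}
  Choose \(w_n\in\U(N)\) as in Theorem~\ref{the:Popa}.(1) for \(Q=B\). In \(L^2(\basic,\Tr)\),
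  \[
    \langle w_ny_1e_By_2w_n^*,y_3e_By_4\rangle=\tau\bigl(E_B(y_3^*w_ny_1)E_B(y_2w_n^*y_4^*)\bigr)\to0
  \]
  for all \(y_i\in M\). So no nonzero vector in this bimodule commutes with~\(N\). Let \(g\in\Gamma\) and \(y\defeq u_g^*z\). Then \(\mu_{\kappa,z,n}(\{g\})=\sum_x\kappa^n(x)\langle xe_Bx^*,y^*e_By\rangle\), and this converges to~\(0\).
\end{proof}

\begin{lemma}
  \label{lem:average}
  Let \(z\in M\) and \(w\in\U(M)\). There is a positive, finitely additive measure~\(\nu\) on~\(\Bor\) of total mass~\(\norm{z}_2^2\) such that, for every random walk~\(\kappa\) in~\(N\),
  \[
    \sum_x\kappa^n(x)\,\varphi\bigl((zxw)^*1_U(zxw)\bigr)\to\nu(U)\qquad\text{uniformly for }U\in\Bor.
  \]
\end{lemma}

\begin{proof}
  For \(v,v'\in M\), let
  \[
    F_n(v,v';U)\defeq\sum_x\kappa^n(x)\,\varphi\bigl((zxv')^*1_U(zxv)\bigr).
  \]
  This is sesquilinear in \((v,v')\) and bounded by \(\norm{z}^2\norm{v}_2\norm{v'}_2\). Assume that \(v'\in\Nor(N)\). Then \(a\defeq v'^*x^*v'\) is a unitary in~\(N\), and \(zxv'a=zv'\). So~\eqref{eq:central} gives
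  \[
    F_n(v,v';U)=\varphi\Bigl((zv')^*1_U\,z\Bigl(\sum_x\kappa^n(x)\,xvv'^*x^*\Bigr)v'\Bigr).
  \]
  The inner sum converges in~\(\norm{\cdot}_2\) to \(E_{N'\cap M}(vv'^*)\). Hence \(F_n(v,v';U)\) converges uniformly in~\(U\), to a limit that does not depend on~\(\kappa\). Since~\(N\) is regular, the linear span of~\(\Nor(N)\) is \(\norm{\cdot}_2\)-dense in~\(M\). So the same holds for all \(v,v'\in M\). Each \(F_n(w,w;\cdot)\) is a positive measure of total mass~\(\norm{z}_2^2\), and we let~\(\nu\) be the limit.
\end{proof}

The next proposition shows that a single measure~\(\nu\) controls two different random walks at almost all times.

\begin{proposition}
  \label{pro:compare}
  Let \(\kappa_1,\kappa_2\) be random walks in~\(N\), let \(z\in M\) with \(\norm{z}\le1\), and let \(\eps>0\). There are \(h\in\Gamma\), \(I\in\omega\), and a positive, finitely additive measure~\(\nu\) on~\(\Bor\) of total mass~\(\norm{z}_2^2\) such that
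  \[
    \mu_{\kappa_i,z,n}(S)\le\nu(\widehat S)+\eps,\qquad\text{where }
    \widehat S\defeq\bigcup_{g\in Sh\cap V^{-1}}g\widetilde W\in\Bor,
  \]
  for all \(S\subseteq\Gamma\), \(n\in I\) and \(i=1,2\).
\end{proposition}

\begin{proof}
  By~\ref{G1}, there is \(h'\in\Gamma\) with \((2\abs{K}+4)\varphi(P_{h'W^c})^{1/2}<\eps/3\). For the same reason, there is \(h\in\Gamma\) such that \(J\defeq(hV^c)^{-1}\) satisfies \(\mu_{\kappa_i,z}(\overline J)<\eps/3\) for \(i=1,2\). Put \(w\defeq u_hu_{h'}^*\) and let~\(\nu\) be as in Lemma~\ref{lem:average}.

  Let \(x\in\U(N)\). Since \(gh\in V^{-1}\) for all \(g\notin J\), we have
  \[
    \norm{(zx)_S}_2^2\le\norm{(zxu_h)_{Sh\cap V^{-1}}}_2^2+\norm{(zx)_J}_2^2.
  \]
  If \(S_0\subseteq Sh\cap V^{-1}\) is finite, then \(\overline{S_0W}\subseteq\widehat S\), so that \(P_{S_0W}\le1_{\widehat S}\). We apply Proposition~\ref{pro:product} to~\(S_0\), the contraction~\(zxu_h\), and the state \(Z\mapsto\varphi(u_{h'}Zu_{h'}^*)\). Taking the supremum over~\(S_0\) gives
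  \[
    \norm{(zxu_h)_{Sh\cap V^{-1}}}_2^2\le\varphi\bigl((zxw)^*1_{\widehat S}(zxw)\bigr)+\eps/3.
  \]
  Now we average over~\(x\) with respect to~\(\kappa_i^n\). The claim holds for all~\(n\) such that \(\mu_{\kappa_i,z,n}(J)<\eps/3\) and the uniform error in Lemma~\ref{lem:average} is below~\(\eps/3\), for \(i=1,2\). The set of these~\(n\) belongs to~\(\omega\).
\end{proof}

\begin{proposition}
  \label{pro:relative}
  \(\mu_{\kappa,z}(\beta_\N\Gamma)=0\) for all \(\kappa\) and~\(z\).
\end{proposition}

\begin{proof}
  We may assume \(\norm{z}\le1\). Suppose that \(\mu_{\kappa,z}(\overline{\Gamma_r})=3\eps>0\) for some~\(r\). Apply Proposition~\ref{pro:compare} with \(\kappa_1=\kappa_2=\kappa\). If \(F\subseteq\Gamma\) is finite, then Lemma~\ref{lem:no_atoms} gives \(n\in I\) with \(\mu_{\kappa,z,n}(\Gamma_r\setminus F)>2\eps\). So there is a finite set \(S\subseteq\Gamma_r\setminus F\) with \(\mu_{\kappa,z,n}(S)>2\eps\), and then \(\nu(\widehat S)>\eps\). By recursion, we find pairwise disjoint finite sets \(S_1,S_2,\dotsc\subseteq\Gamma_r\) with \(\nu(\widehat{S_j})>\eps\) for all~\(j\).

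  The sets~\(S_jh\) are pairwise disjoint and contained in~\(\Gamma_{r+\abs{h}}\). By Lemma~\ref{lem:thicken},
  \[
    \sum_{j=1}^m1_{\widehat{S_j}}\le\sum_{j=1}^m\ \sum_{g\in S_jh\cap V^{-1}}1_{\overline{gW'}}.
  \]
  The right-hand side is a continuous function on~\(\beta\Gamma\). By~\ref{G4}, it is at most~\(C_{r+\abs{h}}\) on the dense subset~\(\Gamma\), hence everywhere. Integration with respect to~\(\nu\) gives \(m\eps\le C_{r+\abs{h}}\) for all~\(m\), which is absurd.
\end{proof}

\begin{proposition}
  \label{pro:unique}
  If~\(T\) is a cut, then \(\mu_{\kappa,z}(\overline T)\) does not depend on~\(\kappa\).
\end{proposition}

\begin{proof}
  We may assume \(\norm{z}\le1\). Apply Proposition~\ref{pro:compare} to two random walks \(\kappa_1,\kappa_2\) and \(\eps>0\). Choose~\(r\) as in~\ref{G5} for the resulting element~\(h\) and for both cuts \(T\) and~\(T^c\). Put \(S_1\defeq T\setminus\Gamma_r\) and \(S_2\defeq T^c\setminus\Gamma_r\). Then \(\widehat{S_1}\subseteq\overline T\) and \(\widehat{S_2}\subseteq\overline{T^c}\), so these two sets are disjoint. The limit measures vanish on~\(\overline{\Gamma_r}\) by Proposition~\ref{pro:relative}. Hence
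  \[
    \mu_{\kappa_1,z}(\overline T)+\mu_{\kappa_2,z}(\overline{T^c})
    \le\nu(\widehat{S_1})+\nu(\widehat{S_2})+2\eps\le\norm{z}_2^2+2\eps.
  \]
  This says that \(\mu_{\kappa_1,z}(\overline T)\le\mu_{\kappa_2,z}(\overline T)+2\eps\). Now let \(\eps\to0\) and exchange \(\kappa_1\) and~\(\kappa_2\).
\end{proof}

\section{Cartan subalgebras and primeness}
\label{sec:main}

We can now prove the main theorem. We repeat all its hypotheses.

\begin{theorem}
  \label{the:main}
  Let a countable acylindrically hyperbolic group~\(\Gamma\) act by trace preserving automorphisms on a tracial von Neumann algebra~\(B\) with separable predual. Let~\(N\) be a regular subalgebra of \(M=B\rtimes\Gamma\).
  \begin{enumerate}
  \item If~\(N\) is amenable relative to~\(B\), then \(N\prec B\).
  \item In any case, \(N\prec B\) or \(N'\cap M\prec B\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  If one of the claims fails, then Assumption~\ref{ass} holds. Fix a random walk~\(\kappa\) in~\(N\); one exists because~\(N\) has separable predual. For a cut~\(T\), define an operator on~\(L^2M\) as the weak limit
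  \[
    \Psi(T)\defeq\lim_{n\to\omega}\sum_x\kappa^n(x)\,\rho(x)^*P_T\rho(x).
  \]
  Then \(\langle\Psi(T)z,z\rangle=\mu_{\kappa,z}(\overline T)\) for \(z\in M\), and \(\Psi(gT)=u_g\Psi(T)u_g^*\) for \(g\in\Gamma\).

  We claim that \(\Psi(T)\in M\). Let \(v\in\Nor(N)\). The image~\(\kappa'\) of~\(\kappa\) under \(x\mapsto vxv^*\) is another random walk in~\(N\). Lemma~\ref{lem:right} applies to the state
  \[
    \psi(Z)\defeq\lim_{n\to\omega}\sum_x(\kappa')^n(x)\,\langle Zx,x\rangle,\qquad Z\in\Bound(L^2M).
  \]
  Since \(zvx=z(vxv^*)v\), we have
  \[
    \mu_{\kappa,zv}(U)=\psi(\rho(v)^*z^*1_Uz\rho(v)),\qquad\mu_{\kappa',z}(U)=\psi(z^*1_Uz)
  \]
  for all Borel sets~\(U\). So these two measures agree on right invariant sets. By Lemma~\ref{lem:cuts}, they agree on \(\overline T\setminus\beta_\N\Gamma\). Both vanish on~\(\beta_\N\Gamma\) by Proposition~\ref{pro:relative}. Together with Proposition~\ref{pro:unique}, this gives
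  \[
    \langle\Psi(T)zv,zv\rangle=\mu_{\kappa,zv}(\overline T)=\mu_{\kappa',z}(\overline T)=\mu_{\kappa,z}(\overline T)=\langle\Psi(T)z,z\rangle
  \]
  for all \(z\in M\). Thus \(\Psi(T)\) commutes with~\(\rho(v)\). Since~\(N\) is regular, \(\Psi(T)\in\rho(M)'=M\) as claimed.

  Now \(m(S)\defeq\mu_{\kappa,1}(\overline S)\) is a finitely additive probability measure on the subsets of~\(\Gamma\). If~\(T\) is a cut and \(g\in\Gamma\), then
  \[
    m(gT)=\tau(u_g\Psi(T)u_g^*)=\tau(\Psi(T))=m(T).
  \]
  So~\ref{G1} forces \(m(V^c)=m(W^c)=0\). This is impossible because \(V^c\cup W^c=\Gamma\).
\end{proof}

\begin{corollary}
  \label{cor:Cartan}
  Let \(\Lambda=\Lambda_1\times\dotsb\times\Lambda_l\) be a product of \(l\ge1\) countable acylindrically hyperbolic groups. For any free, ergodic, measure preserving action of~\(\Lambda\) on a standard probability space~\(X\), every Cartan subalgebra of \(L^\infty(X)\rtimes\Lambda\) is unitarily conjugate to~\(L^\infty(X)\).
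\end{corollary}

\begin{proof}
  Let~\(A\) be a Cartan subalgebra of the II\(_1\) factor \(M\defeq L^\infty(X)\rtimes\Lambda\). By Theorem~\ref{the:Popa}, it suffices to prove \(A\prec L^\infty(X)\). For \(l=1\), this is Theorem~\ref{the:main}.(1). The passage to products is standard (compare~\cite{PV1}), and we include an argument.

  Fix~\(i\) and write \(M=B_i\rtimes\Lambda_i\) with \(B_i\defeq L^\infty(X)\rtimes\prod_{j\neq i}\Lambda_j\). Let~\(P^i_F\) for \(F\subseteq\Lambda_i\) be the associated projections. Call \(y\in M\) \emph{tight} if
  \[
    \inf_{F\text{ finite}}\ \sup_{a\in\U(A)}\norm{ay-P_F^i(ay)}_2=0.
  \]
  The tight elements form a \(\norm{\cdot}_2\)-closed subspace of~\(M\). It is stable under right multiplication by the algebraic crossed product, hence by~\(M\). It is also stable under left multiplication by \(v\in\Nor(A)\): write \(avy=v(v^*av)y\) and approximate the first factor in~\(\norm{\cdot}_2\) by elements of the algebraic crossed product. Since~\(A\) is regular, the tight elements form a two-sided ideal. Theorem~\ref{the:main}.(1) gives \(A\prec B_i\). The partial isometry in Theorem~\ref{the:Popa}.(2) is tight because~\(P_F^i\) commutes with~\(\rho(B_i)\). As II\(_1\) factors are simple, it follows that~\(1\) is tight.

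  So there are finite sets \(F_i\subseteq\Lambda_i\) with \(\norm{a-P^i_{F_i}(a)}_2\le1/(2l)\) for all \(a\in\U(A)\) and all~\(i\). Then \(\norm{a_{F_1\times\dotsb\times F_l}}_2\ge1/2\) for all \(a\in\U(A)\). This excludes case~(1) in Theorem~\ref{the:Popa} for \(Q=L^\infty(X)\).
\end{proof}

A II\(_1\) factor is \emph{prime} if it is not a tensor product of two II\(_1\) factors.

\begin{corollary}
  \label{cor:prime}
  Let~\(\Gamma\) be a countable acylindrically hyperbolic group. Then~\(L\Gamma\) has no diffuse, amenable, regular subalgebra. In particular, it has no Cartan subalgebra. If~\(L\Gamma\) is a factor, then it is prime. And \(L^\infty(X)\rtimes\Gamma\) is prime for any free, ergodic, measure preserving action on a standard probability space.
\end{corollary}

\begin{proof}
  A diffuse subalgebra~\(N\) satisfies \(N\not\prec\C\). So the first claim is Theorem~\ref{the:main}.(1) for \(B=\C\). The second follows because~\(\Gamma\) is infinite, so that maximal abelian subalgebras of~\(L\Gamma\) are diffuse. Let~\(B\) be abelian and suppose that \(B\rtimes\Gamma=N\mathbin{\overline\otimes}Q\) with II\(_1\) factors \(N,Q\). Then~\(N\) is regular and~\(Q\) is its relative commutant. By Theorem~\ref{the:main}.(2), a corner of \(N\) or~\(Q\) has a nonzero \(^*\)-homomorphism to the abelian algebra~\(B\). This is impossible.
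\end{proof}

\begin{example}
  Let~\(\Gamma\) be the mapping class group of a closed orientable surface of genus at least~\(3\). Its action on the curve complex shows that it is acylindrically hyperbolic~\cite{Bowditch}. Take free, ergodic, probability measure preserving actions of~\(\Gamma\) on~\(X\) and of an arbitrary countable group~\(\Lambda\) on~\(Y\), with \(L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda\). By Corollary~\ref{cor:Cartan} and~\cite{FM}, the two actions are orbit equivalent. Kida~\cite{Kida} has shown that any free action that is orbit equivalent to such an action of~\(\Gamma\) is virtually conjugate to it. Thus the crossed product factor determines the group and the action up to finite normal subgroups and passage to subgroups of finite index.
\end{example}

\begin{example}
  The group \(\Z^2\rtimes\mathrm{SL}_2(\Z)\) has a nonelementary action on a tree through its quotient \(\mathrm{SL}_2(\Z)\). Its von Neumann algebra is \(L^\infty(\mathbb T^2)\rtimes\mathrm{SL}_2(\Z)\), which has the Cartan subalgebra \(L^\infty(\mathbb T^2)\). So Theorem~\ref{the:main} fails for nonelementary actions that are not acylindrical. Here the set~\(K\) in the proof of Proposition~\ref{pro:gate} contains~\(\Z^2\), so it is no longer finite.
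\end{example}

\begin{thebibliography}{99}

\bibitem{Balasubramanya} S.~H. Balasubramanya, \emph{Acylindrical group actions on quasi-trees}, Algebr. Geom. Topol. \textbf{17} (2017), 2145--2176.

\bibitem{BIP} R. Boutonnet, A. Ioana, and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{54} (2021), 445--482. arXiv:1809.01881.

\bibitem{Bowditch} B.~H. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008), 281--300.

\bibitem{CIK} I. Chifan, A. Ioana, and Y. Kida, \emph{\(W^*\)-superrigidity for arbitrary actions of central quotients of braid groups}, Math. Ann. \textbf{361} (2015), 563--582.

\bibitem{CKP} I. Chifan, Y. Kida, and S. Pant, \emph{Primeness results for von Neumann algebras associated with surface braid groups}, Int. Math. Res. Not. IMRN (2016), 4807--4848.

\bibitem{CS} I. Chifan and T. Sinclair, \emph{On the structural theory of II\(_1\) factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 1--33.

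\bibitem{CSU} I. Chifan, T. Sinclair, and B. Udrea, \emph{On the structural theory of II\(_1\) factors of negatively curved groups, II: Actions by product groups}, Adv. Math. \textbf{245} (2013), 208--236.

\bibitem{FM} J. Feldman and C.~C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem{Ge} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras. II}, Ann. of Math. (2) \textbf{147} (1998), 143--157.

\bibitem{Ioana} A. Ioana, \emph{Cartan subalgebras of amalgamated free product II\(_1\) factors}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 71--130.

\bibitem{Kida} Y. Kida, \emph{Orbit equivalence rigidity for ergodic actions of the mapping class group}, Geom. Dedicata \textbf{131} (2008), 99--109.

\bibitem{KM} J. Ko and R. Meyer, \emph{Existence of groupoid models for diagrams of groupoid correspondences}, arXiv preprint (2022).

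\bibitem{Manning} J.~F. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. \textbf{9} (2005), 1147--1185.

\bibitem{MR} T. Mei and \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

\bibitem{Ozawa} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004), 111--117.

\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of II\(_1\) factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010), 713--749.

\bibitem{Popa:injective} S. Popa, \emph{Maximal injective subalgebras in factors associated with free groups}, Adv. Math. \textbf{50} (1983), 27--48.

\bibitem{Popa:Betti} S. Popa, \emph{On a class of type II\(_1\) factors with Betti numbers invariants}, Ann. of Math. (2) \textbf{163} (2006), 809--899.

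\bibitem{Popa:strong} S. Popa, \emph{Strong rigidity of II\(_1\) factors arising from malleable actions of \(w\)-rigid groups. I}, Invent. Math. \textbf{165} (2006), 369--408.

\bibitem{PV1} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II\(_1\) factors arising from arbitrary actions of free groups}, Acta Math. \textbf{212} (2014), 141--198.

\bibitem{PV2} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II\(_1\) factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.

\bibitem{Voiculescu} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory. III. The absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\end{thebibliography}
\end{document}
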